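\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\bb}{\mathsf b}\newcommand{\cc}{\mathsf c}
\newcommand{\C}{\mathcal C}\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}\newcommand{\la}{\lambda}
\newcommand{\df}{\operatorname{def}}

\title{\Large\textbf{Strong well-posedness and numerical approximation of the stochastic heat equation with a reaction term of regularity above $-9/4$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

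\begin{abstract}
We consider the stochastic heat equation on the circle with additive space-time white noise and a reaction term of Besov regularity $\gamma$. In the literature, strong solutions and their numerical approximation are available down to $\gamma=-1$, and solutions in law for $\gamma>-3/2$. We prove that for every $\gamma>-9/4$ the mollified equations converge strongly, independently of the mollification, once one explicit counterterm is subtracted. The limit is a strong solution, it is path-by-path unique, and a tamed Euler finite-difference scheme converges to it at a polynomial rate. No counterterm is needed for $\gamma>-2$, nor for the derivative of a Dirac mass. The threshold $-9/4=3/4-3$ is the Mytnik--Perkins exponent, read on the third antiderivative of the reaction term.

The proof combines the comparison principle with an induction on scales for the linearised equation, in which the cancellations are supplied by the Gibbs measure.
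\end{abstract}

\noindent\textit{\textbf{Keywords and phrases:} regularisation by noise, renormalisation, path-by-path uniqueness, finite differences.}

\medskip\noindent\textbf{MSC2020 subject classification:} 60H15, 60H17, 60H50, 65C30.

\section{Introduction}

For reaction-diffusion equations forced by space-time white noise, Gy\"ongy \cite{Gy} showed that finite differences converge with strong order $1/2$ in space when the reaction term is Lipschitz, and this order is optimal \cite{DG}. The noise allows much rougher reaction terms. Any strong approximation presupposes that the solution is a function of the noise, so the first question is how far this remains true. We study it for
\begin{equation}\label{eq:spde}
\partial_tu=\Delta u+b(u)+\sqrt2\,\xi\quad\text{on }(0,1]\times\T,\qquad \T=\R/\mathbb Z,
\end{equation}
where $\xi$ is a space-time white noise and $b\in\B^\gamma:=\B^\gamma_{\infty,\infty}(\R)$. The factor $\sqrt2$ is a convenience which disappears on rescaling $u$.

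Gy\"ongy and Pardoux \cite{GP} proved strong well-posedness for bounded measurable $b$, and Butkovsky, Dareiotis and Gerencs\'er \cite{BDG} recovered the optimal numerical rate for such drifts. Bounebache and Zambotti \cite{BZ} constructed weak solutions when $b$ is a measure. By stochastic sewing \cite{Le}, Athreya, Butkovsky, L\^e and Mytnik \cite{ABLM} obtained strong well-posedness for $\gamma>-1$ and for finite measures, and weak existence for $\gamma>-3/2$. Butkovsky and Mytnik \cite{BM} added uniqueness in law for $\gamma>-3/2$. Our starting point is the work of Gouden\`ege, Haress and Richard \cite{GHR}, who proved that a tamed Euler finite-difference scheme converges strongly throughout the strong regime of \cite{ABLM}.

We prove strong existence, path-by-path uniqueness and convergence of the scheme for all
\[
\gamma>-\tfrac94 .
\]
This range extends past $\gamma=-2$, where the equation is renormalised as follows. Write $b=-\frac12h'''+g$, with $g$ smooth and $h$ H\"older continuous of order $\theta=\gamma+3$, and replace $b$ by $\bb[h]+g$, where
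\begin{equation}\label{eq:bh}
\bb[h]:=-\tfrac12h'''-h'h''=F',\qquad F=-\tfrac12\big(h''+(h')^2\big).
\end{equation}
Thus $e^h$ is the ground state of $-\frac12\partial^2-F$. For $\theta<1$ the counterterm $h'h''$ has no meaning as a distribution. We show that the \emph{solution} nevertheless depends continuously on $h$ when $\theta>3/4$.

\medskip
Let us describe the argument. Mollify $h$ at frequency $\la$. The main estimate, Proposition~\ref{prop:step}, says that the linearised equation stays close to the heat equation for a time $\tau$ slightly shorter than $\la^{-4(1-\theta)}$. During this time, multiplying $\la$ by a constant moves the solution by less than $\la^{-1}$. If $\theta>3/4$ then $\la^{-1}\ll\tau$, so a small constant added to the drift outweighs the error at every step. The comparison principle traps all finer approximations between two barriers, and Girsanov's theorem shows that the barriers are close. The linearised equation need not be controlled beyond time $\tau$.

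The difficulty lies in the main estimate, because the potential $b'(u)$ of the linearised equation has size $\la^{4-\theta}$ and is not Gaussian. We do not expand it. We pass from one length scale to the next by splitting the linearised flow into fluctuation and conditional mean. The fluctuation averages out in space and time. The mean is controlled through the Gibbs measure, which by \eqref{eq:bh} is the loop measure of the diffusion with drift $h'$.

Several ingredients are borrowed. Pairing comparison with Girsanov's theorem goes back to \cite{GP}. The exponent $3/4$ is that of Mytnik and Perkins \cite{MP} for multiplicative noise, and Li, Xiong and Yang \cite{LXY} reach it by a related balance between short time steps and local errors. Our notion of solution follows Davie \cite{Da07,Da08}. We also use the It\^o trick \cite{GJ}, Harnack inequalities by change of measure \cite{ATW}, and generalised couplings \cite{KS,BM}. The ground state representation and the Lyons--Zheng decomposition were applied to the skew equation in \cite{LLZ}.

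\paragraph{Organisation of the paper.} Section~\ref{sec:2} contains the definitions and results. In Section~\ref{sec:3} they are deduced from Proposition~\ref{prop:step}. Section~\ref{sec:4} is devoted to the Gibbs measure, and Section~\ref{sec:5} to the induction on scales and the proof of that proposition. Two deterministic lemmas are in the Appendix.

\section{Framework and results}\label{sec:2}

\subsection{Notations and definitions}

\begin{itemize}[itemsep=1pt]
\item We fix $\theta\in(3/4,1)$ and set
\[
\delta=\frac{4\theta-3}{16},\qquad \beta=4(1-\theta)+8\delta\in(\tfrac12,1),\qquad \tau_j=2^{-j},\qquad \la_j=2^{j/\beta}.
\]
\item $P_t$ and $p_t$ are the semigroup and kernel of $\Delta$ on $\T$, and $G_t$ is the Gaussian semigroup on $\R$. We put $O_t=\sqrt2\int_0^tP_{t-s}\,\xi(ds)$.
\item On $\R$, $\C^\theta$ is the space of bounded $\theta$-H\"older functions and $\C^1$ that of bounded Lipschitz functions. For a number $\varepsilon\in(0,1/8)$ depending only on $\theta$, fixed in Section~\ref{sec:31}, we write $\C=\C^{1/2-\varepsilon}(\T)$ and
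\[
\|w\|_{*,T}=\sup_{[0,T]\times\T}|w|+\sup_{s,t\le T,\ x,y\in\T}\frac{|w_t(x)-w_s(y)|}{(|t-s|^{1/2}+|x-y|)^{1/2-\varepsilon}},\qquad \|w\|_*=\|w\|_{*,1}.
\]
\item A \emph{datum} is a triple $(h,g,u_0)$ with $\|h\|_{\C^\theta}+\|g\|_{\C^1}+\|u_0\|_\C\le M$. It is \emph{smooth} if $h\in\C_b^\infty$.
\item Positive constants $C,c$ may depend on $\theta$, $M$ and the order of a moment. When they occur as exponents of $\la$ or $L$, they depend on $\theta$ only. Estimates involving $\la$ or $j$ are asserted for $\la$ or $j$ large enough, depending on $\theta$ and $M$.
\end{itemize}

We use two standard facts about \eqref{eq:spde} with a Lipschitz drift. First, for each realisation of the noise the solution is nondecreasing in the drift and in the initial condition. Second, suppose that an adapted term bounded by $\Gamma\le C$ is added to the drift. By Girsanov's theorem, the new law has a density $\mathcal Z$ with respect to the old one, and $\|\mathcal Z-1\|_{L^2}\le C\Gamma$.

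\subsection{Definition of solutions and the numerical scheme}

Given a datum, let $h_j=G_{\la_j^{-2}}h$. Denote by $U^j_{s,t}v$ the value at time $t$ of the solution of \eqref{eq:spde} with drift $\bb[h_j]+g$ that equals $v$ at time $s$. This flow is defined for each realisation of $O$, simultaneously for all $v\in C(\T)$. The \emph{defect} of a path $w$ is
\[
\df_j(w)=\max_{s\in\{0,\tau_j,\dots,1-\tau_j\}}\big\|w_{s+\tau_j}-U^j_{s,s+\tau_j}w_s\big\|_\infty .
\]

\begin{definition}\label{def:sol}
For a given realisation of the noise, a continuous function $w:[0,1]\times\T\to\R$ is a solution with datum $(h,g,u_0)$ if $w_0=u_0$ and $\df_j(w)=o(\tau_j)$ as $j\to\infty$.
\end{definition}

For a smooth datum $\bb[h_j]\to\bb[h]$ uniformly, so the mild solution with drift $\bb[h]+g$ is a solution in this sense.

The scheme is that of \cite{GHR}, with the counterterm included in the taming. Let $\T_n=(2n)^{-1}\mathbb Z/\mathbb Z$ and $\Delta t=c_0(2n)^{-2}$, with $c_0<1/2$ fixed. Let $\Delta_n$ be the three-point Laplacian on $\T_n$. Put $k=\lfloor n^{1/12}\rfloor$ and $b_n=\bb[G_{1/k}h]+g$. For $x\in\T_n$ and $t\in\Delta t\,\mathbb N$, set $u^n_0(x)=u_0(x)$ and
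\begin{equation}\label{eq:scheme}
u^n_{t+\Delta t}(x)=u^n_t(x)+\Delta t\big(\Delta_nu^n_t(x)+b_n(u^n_t(x))\big)+2\sqrt2\,n\,\xi\big([t,t+\Delta t]\times[x,x+\tfrac1{2n}]\big).
\end{equation}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\theta\in(3/4,1)$.
\begin{enumerate}[label=(\alph*)]
\item \underline{Well-posedness}: for every datum, almost surely there is exactly one solution $u$. It is adapted to the filtration of $\xi$.
\item \underline{Stability}: for every $m\ge1$ there are $\kappa>0$ and $C$ such that the solutions with data $(h,g,u_0)$ and $(\tilde h,\tilde g,\tilde u_0)$ satisfy
\begin{equation}\label{eq:stab}
\Big\|\sup_{[0,1]\times\T}|u-\tilde u|\Big\|_{L^m(\Omega)}\le C\big(\|h-\tilde h\|_\infty+\|g-\tilde g\|_\infty+\|u_0-\tilde u_0\|_\infty\big)^\kappa .
\end{equation}
\end{enumerate}
\end{theorem}

Uniqueness in (a) holds among all continuous paths, with no adaptedness or regularity assumption. By (b), the solution does not depend on the particular mollification used in Definition~\ref{def:sol}.

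To return to a given distribution $b$, fix a Fourier multiplier $\mathsf H$ whose symbol is smooth and even, vanishes near $0$ and equals $1$ outside a compact set.

\begin{corollary}\label{cor:b}
Let $u_0\in\bigcap_{\alpha<1/2}\C^\alpha(\T)$. In both cases below, the solutions of \eqref{eq:spde} with the stated drifts converge in $L^m(\Omega;C([0,1]\times\T))$ for every $m$. The limit is a solution given by Theorem~\ref{thm:main} and does not depend on the approximating sequence.
\begin{enumerate}[label=(\alph*)]
\item \underline{With counterterm}: let $b\in\B^\gamma$ with $\gamma>-9/4$. Let $b^k\in\C^\infty_b$ be bounded in $\B^\gamma$ and converge to $b$ in $\B^{\gamma'}$ for all $\gamma'<\gamma$. The drifts are
\[
b^k-(h^k)'(h^k)'',\qquad h^k=-2\,\partial^{-3}\mathsf Hb^k .
\]
\item \underline{Without counterterm}: let $b=B''+g_0$ with $B\in L^\infty$ and $g_0\in\C^1$. Let $B^k\in\C_b^\infty$ be uniformly bounded with $\sup_z\int_z^{z+1}|B^k-B|\to0$, and let $g_0^k$ be bounded in $\C^1$ and converge uniformly to $g_0$. The drifts are $(B^k)''+g_0^k$.
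\end{enumerate}
\end{corollary}

Case (b) contains every $b\in\B^\gamma$ with $\gamma>-2$. It also contains the multiples of $\delta_0'$, which describe a string attracted or repelled by its local time at zero. The spaces $\B^\gamma_{p,\infty}$ are covered through their embedding in $\B^{\gamma-1/p}$.

\begin{theorem}\label{thm:num}
For every datum and every $m\ge1$ there are $\kappa>0$ and $C$ such that the scheme \eqref{eq:scheme} satisfies
\[
\Big\|\max_{t\in\Delta t\,\mathbb N\cap[0,1],\ x\in\T_n}|u_t(x)-u^n_t(x)|\Big\|_{L^m(\Omega)}\le Cn^{-\kappa}.
\]
\end{theorem}

\subsection{Discussion on the threshold}

This subsection is heuristic and is not used later. At large scales, the component of $h$ at frequency $\la$ acts like a multiplicative white noise whose coefficient has size $\la^{-\theta}$ and slope $\la^{1-\theta}$. Over a time $\tau$ it moves the solution by $\la^{-\theta}\tau^{1/4}$, and it is perturbative as long as $\la^{1-\theta}\tau^{1/4}\ll1$. The error per unit time is therefore $\la^{3-4\theta}$. The same count governs equations with a $\theta$-H\"older noise coefficient, for which uniqueness can fail when $\theta<3/4$ \cite{MMP}. We thus expect $-9/4$ to be sharp, but we do not prove this. Nor do we optimise $\kappa$: for $\gamma>-1$ the rates of \cite{GHR} are better than ours.

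\section{Convergence of the approximations}\label{sec:3}

\subsection{Organisation of the proofs of the main results}\label{sec:31}

For $\la\ge2$ put $\tau=\la^{-\beta}$, and consider the condition
\begin{equation}\label{eq:H}
h\in\C_b^\infty,\qquad \|h\|_\infty\le M,\qquad \|h^{(i)}\|_\infty\le M\la^{i-\theta}\quad(1\le i\le5).
\end{equation}
Define the convex sets
\[
\G_L=\big\{v\in C(\T):\ |v(x)-v(y)|\le L(|x-y|^{1/2}+\la^{-1})\text{ for all }x,y\big\}.
\]
They are preserved by $P_t$. The following proposition is proven in Section~\ref{sec:5}.

\begin{proposition}\label{prop:step}
There is $\cc\in(0,1)$, depending only on $\theta$, with the following property. Let $h^0,h^1$ satisfy \eqref{eq:H} and $\|h^1-h^0\|_\infty\le M\la^{-\theta}$. Let $\|g\|_{\C^1}\le M$, and let $\varphi^0,\varphi^1$ be deterministic functions of $(t,x)$ bounded by $1$. Let $v^0,v^1\in\G_{\la^\cc}$ with $\|v^1-v^0\|_\infty\le1$. Denote by $U^i$ the solution with drift $\bb[h^i]+g+\varphi^i$ started from $v^i$, and put $k=v^1-v^0$, $\varphi=\varphi^1-\varphi^0$. Then, with probability at least $1-\exp(-\la^\cc)$,
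\begin{gather}
\|U^0_\tau-P_\tau v^0-O_\tau\|_\infty\le\tau^{1/4},\label{eq:step1}\\
\Big\|U^1_\tau-U^0_\tau-P_\tau k-\int_0^\tau P_{\tau-s}\varphi_s\,ds\Big\|_\infty\le\la^{-\delta/3}\big(\la^{-1}+\|k\|_\infty+\tau\|\varphi\|_\infty\big).\label{eq:step2}
\end{gather}
\end{proposition}

We say that it is used \emph{at level $i$} when $\la=\la_i$, so that $\tau=\tau_i$. The pair $(h_i,h_{i+1})$ satisfies its assumptions at level $i$, after $M$ is multiplied by a constant. By the Markov property it applies on any interval $[s,s+\tau_i]$, with starting points and forcings that are known at time $s$.

We fix $\varepsilon=\cc/8$. If $\|v\|_\C\le\la_j^{\cc/2}$ and $i\ge j$, then at level $i$ we have $v\in\G_{\la_i^{3\cc/4}}$. Hence every continuous function within distance $\la_i^{-1}$ of $v$ is an allowed starting point at that level.

We first compare a smooth equation with its mollification over one step, then derive a bound on the whole time interval, and finally construct the barriers.

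\subsection{A priori estimates}

In this subsection the datum is smooth. The constants do not depend on the derivatives of $h$.

\begin{lemma}\label{lem:short}
Let $\|v\|_\C\le\frac12\la_j^{\cc/2}$, and let $\varphi$ be deterministic with $\|\varphi\|_\infty\le1$. Let $u$ be the solution with drift $\bb[h]+g+\varphi$ started from $v$, and add $\varphi$ to the drift of the flows $U^i$. With probability at least $1-\exp(-\la_j^{\cc/4})$,
\[
\|u-P_\cdot v\|_{*,\tau_j}\le\la_j^{\cc/4}\qquad\text{and}\qquad\|u_{\tau_j}-U^j_{0,\tau_j}v\|_\infty\le\la_j^{-1}.
\]
\end{lemma}

\begin{proof}
Let $T$ be the first time at which $\|u_t-P_tv\|_\C$ reaches $\la_j^{\cc/4}$, capped at $\tau_j$. Then $\|u_t\|_\C\le\la_j^{\cc/2}$ on $[0,T]$. Below, Proposition~\ref{prop:step} is used at most three times on each dyadic interval of each level $i\ge j$. We discard the corresponding exceptional events, and the event $\|O\|_*>\frac12\la_j^{\cc/4}$. Their total probability is at most $\exp(-\la_j^{\cc/4})$.

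Let $e_i$ be the largest value of $\|u_{s+\tau_i}-U^i_{s,s+\tau_i}u_s\|_\infty$ over the dyadic intervals $[s,s+\tau_i]\subset[0,T]$. We claim that $e_i\le\la_i^{-1}$ for all $i\ge j$. This holds for very large $i$, since $e_i\le C_h\la_i^{-2}$ with a constant depending on the derivatives of $h$. Assume it for $i+1$, and cut $[s,s+\tau_i]$ at its midpoint $s'$. Apply \eqref{eq:step2} at level $i+1$ to the starting points $u_{s'}$ and $U^{i+1}_{s,s'}u_s$. Apply it also at level $i$ to the pair $(h_i,h_{i+1})$, from $u_s$. This gives
\[
e_i\le\big(2+2\la_{i+1}^{-\delta/3}\big)\la_{i+1}^{-1}+\la_i^{-1-\delta/3}\le\la_i^{-1},
\]
because $2\la_{i+1}^{-1}=2^{1-1/\beta}\la_i^{-1}$ and $\beta<1$. The claim follows by downward induction.

Put $D_{s,t}=\int_s^tP_{t-s'}\big(\bb[h](u_{s'})+g(u_{s'})+\varphi_{s'}\big)ds'$. By the claim and \eqref{eq:step1}, $\|D_{s,t}\|_\infty\le2(t-s)^{1/4}$ on dyadic subintervals of $[0,T]$. Dyadic decomposition extends this to all subintervals, with a larger constant. Lemma~\ref{lem:holder} then gives $\|u-P_\cdot v\|_{*,T}\le C+\frac12\la_j^{\cc/4}<\la_j^{\cc/4}$. Therefore $T=\tau_j$.
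\end{proof}

\begin{proposition}\label{prop:apriori}
The solution with a smooth datum satisfies $\PP(\|u\|_*>z)\le C\exp(-z^c)$ for all $z\ge1$.
\end{proposition}

\begin{proof}
Let $z$ be large. Using a cutoff, we may assume that $h$ has period $4z$, since only its values on $[-z,z]$ matter. Let $\mu$ be the Gibbs measure of Section~\ref{sec:4}, and let $j$ be the largest integer with $\la_j^7\le z$. By Lemma~\ref{lem:gibbs}(c), the set
\[
\mathcal T=\{v:\ \|v-u_0\|_\infty\le\la_j^{-1},\ \|v\|_\C\le C\}
\]
has $\mu(\mathcal T)\ge e^{-z}$. Draw $\hat u_0$ from $\mu(\cdot\,|\,\mathcal T)$, independently of $\xi$. We steer the solution started from $\hat u_0$ onto $u$.

For $i\ge j$ let $s_i=2\tau_j-2\tau_i$, so that $s_{i+1}-s_i=\tau_i$. Let $\hat u$ have drift $\bb[h]+g+\varphi$, where $\varphi$ is defined as follows. With $k_i=\hat u_{s_i}-u_{s_i}$,
\[
\varphi_t=-\tau_i^{-1}P_{t-s_i}k_i\ \mathbf 1_{\{\|k_i\|_\infty\le12\la_i^{-1}\}}\quad\text{on }[s_i,s_{i+1}),\qquad \varphi_t=0\quad\text{for }t\ge2\tau_j .
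\]
Then $|\varphi|\le1$. Suppose that $\|k_i\|_\infty\le12\la_i^{-1}$ and that $u_{s_i},\hat u_{s_i}$ have $\C$-norm at most $\frac12\la_i^{\cc/2}$, as is the case for $i=j$. Apply Lemma~\ref{lem:short} to both processes, and \eqref{eq:step2} to their approximations at level $i$. The linear terms in \eqref{eq:step2} cancel by the choice of $\varphi$. Outside an event of probability $3\exp(-\la_i^{\cc/4})$ we get
\[
\|k_{i+1}\|_\infty\le2\la_i^{-1}+25\la_i^{-1-\delta/3}\le12\la_{i+1}^{-1},
\]
and the $\C$-norms at time $s_{i+1}$ are at most $\frac12\la_i^{\cc/2}+\la_i^{\cc/4}\le\frac12\la_{i+1}^{\cc/2}$. By induction, $u=\hat u$ from time $2\tau_j$ on, outside an event of probability $C\exp(-\la_j^{\cc/4})$.

Outside a similar event, two applications of Lemma~\ref{lem:short} give $\|u\|_{*,2\tau_j}\le z/2$. Finally, we remove $g+\varphi$ by Girsanov's theorem and use Lemma~\ref{lem:gibbs}(b):
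\[
\PP(\|\hat u\|_*>z/2)\le C\big(e^z\,e^{-z^2/C}\big)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $(h,g,u_0)$ be any datum. For $\Gamma\in(0,1]$, let $U^{j,\pm\Gamma}$ be the solutions with drifts $\bb[h_j]+g\pm\Gamma$ started from $u_0$.

\begin{lemma}\label{lem:barrier}
Let $\la_j^{-1}/\tau_j\le\Gamma\le1$.
\begin{enumerate}[label=(\alph*)]
\item With probability at least $1-C\exp(-\la_j^c)$, every path $w$ with $w_0=u_0$ and $\df_j(w)\le\Gamma\tau_j/2$ satisfies $U^{j,-\Gamma}_s\le w_s\le U^{j,+\Gamma}_s$ for all $s\in\tau_j\mathbb N\cap[0,1]$.
\item For every $m$ there is $\kappa>0$ such that $\big\|\sup|U^{j,+\Gamma}-U^{j,-\Gamma}|\big\|_{L^m(\Omega)}\le C\Gamma^\kappa$.
\item Let $\tilde u$ be the solution for a smooth datum whose three components are within $\la_j^{-1}$ of $h,g,u_0$ in the supremum norm. Let $w_0=u_0$ and $w_t=\tilde u_t$ for $t>0$. Then $\df_j(w)\le C\la_j^{-1}$ with probability at least $1-C\exp(-\la_j^c)$.
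\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $U^+=U^{j,+\Gamma}$. By Proposition~\ref{prop:apriori} we may assume that $\|U^+\|_*\le\la_j^{\cc/2}$. Then \eqref{eq:step2}, with $k=0$ and $\varphi=\Gamma$, gives at every grid time $s$
\[
U^+_{s+\tau_j}\ge U^j_{s,s+\tau_j}U^+_s+\Gamma\tau_j/2 .
\]
If $w_s\le U_s^+$, the comparison principle yields $w_{s+\tau_j}\le U^j_{s,s+\tau_j}U^+_s+\Gamma\tau_j/2\le U^+_{s+\tau_j}$. The lower bound is symmetric.

(b) The difference $W=U^{j,+\Gamma}-U^{j,-\Gamma}$ is nonnegative. By Girsanov's theorem and Proposition~\ref{prop:apriori}, $\E W_t(x)\le C\Gamma$. For small $\kappa>0$ we have $\sup W\le C\|W\|_{L^1([0,1]\times\T)}^\kappa\|W\|_*^{1-\kappa}$. All moments of $\|W\|_*$ are bounded, so H\"older's inequality concludes.

(c) By Proposition~\ref{prop:apriori} we may assume that $\|\tilde u\|_*\le\frac12\la_j^{\cc/2}$. By Lemma~\ref{lem:short}, $\tilde u_{s+\tau_j}$ is within $\la_j^{-1}$ of the value obtained from $\tilde u_s$ with drift $\bb[\tilde h_j]+\tilde g$. That value lies between those obtained with the drifts $\bb[\tilde h_j]+g\pm\la_j^{-1}$. By \eqref{eq:step2}, these two are within $C\la_j^{-1}$ of $U^j_{s,s+\tau_j}w_s$.
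\end{proof}

\paragraph{Stability for smooth data.} Let $j$ be the largest integer such that the three differences in \eqref{eq:stab} are at most $\la_j^{-1}$. If there is no large such $j$, Proposition~\ref{prop:apriori} already gives \eqref{eq:stab}. Otherwise take $\Gamma=C\la_j^{-1}/\tau_j=C\la_j^{-(1-\beta)}$. By (a) and (c), both $u$ and $\tilde u$ lie between $U^{j,\pm\Gamma}$ at the positive grid times, outside an event of probability $C\exp(-\la_j^c)$. Now \eqref{eq:stab} follows from (b). Proposition~\ref{prop:apriori} accounts for the exceptional event and for the times between grid points.

\paragraph{Existence.} For a general datum, we have $\|h_{i+1}-h_i\|_\infty\le C\la_i^{-\theta}$. By the previous step, $U^i_{0,\cdot}u_0$ converges uniformly, almost surely and in every $L^m$, to a continuous adapted process $u$. The bound \eqref{eq:stab} passes to the limit. So does the bound of (c) for $\tilde h=h_i$ and fixed $j$. By the Borel--Cantelli lemma, almost surely $\df_j(u)\le C\la_j^{-1}=o(\tau_j)$ for large $j$.

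\paragraph{Uniqueness.} Let $u^{\pm\Gamma}$ be the processes just constructed for the data $(h,g\pm\Gamma,u_0)$. Fix $\Gamma=1/n$. Almost surely, the conclusion of (a) holds for all large $j$. Letting $j\to\infty$, every solution $w$ satisfies $u^{-1/n}\le w\le u^{+1/n}$. By \eqref{eq:stab}, both bounds converge almost surely to $u$ along a subsequence. The null set does not depend on $w$. \qed

\subsection{Proofs of Corollary \ref{cor:b} and Theorem \ref{thm:num}}

\begin{proof}[Proof of Corollary \ref{cor:b}]
(a) Take $3/4<\theta<\min(1,\gamma+3)$ and $g^k=(1-\mathsf H)b^k$. The drift equals $\bb[h^k]+g^k$. The sequences $h^k$ and $g^k$ converge in $\C^\theta$ and $\C^1$, so \eqref{eq:stab} applies.

(b) Let $\mathsf H_N$ be the dilation of $\mathsf H$ to frequency $N$. The kernel of $\partial^{-1}\mathsf H_N$ is bounded, decays rapidly, and has $L^1$ norm $C/N$. Hence for large $N$ the equation
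\[
y=-2\mathsf H_NB-\partial^{-1}\mathsf H_N(y^2)
\]
is solved by a contraction on a ball of $L^\infty$. The map is also a contraction for the norm $\sup_z\int_z^{z+1}|y|$. Put
\[
h=-2\partial^{-1}\mathsf H_NB-\partial^{-2}\mathsf H_N(y^2),\qquad g=g_0+(1-\mathsf H_N)\big(B''+\tfrac12(y^2)'\big).
\]
Then $h'=y$ and $b=-\frac12(y'+y^2)'+g=\bb[h]+g$. Applied to $(B^k,g_0^k)$, this construction gives smooth data that are bounded in $\C^1\times\C^1$ and converge uniformly to $(h,g)$. We conclude by \eqref{eq:stab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:num}]
We have $\|b_n\|_\infty\le Ck^{3/2}$ and $\|b_n\|_{\C^1}\le Ck^2$. The scheme has a mild form in terms of a discrete semigroup $P^n$, bounded on $L^\infty$, its kernel $p^n$, and a discrete stochastic convolution $O^n$ \cite[Section 2]{BDG}. By Lemmas 2.2.7 and 2.2.9 and Corollary 2.3.2 of that paper, for $\alpha<1/2$,
\[
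\|P^n_tv-P_tv\|_\infty\le Cn^{-\alpha}\|v\|_{\C^\alpha},\qquad\|O^n_t(x)-O_t(x)\|_{L^m(\Omega)}\le Cn^{-\alpha}.
\]
Moreover $\|p_t(x,\cdot)-p^n_{t'}(x,\cdot)\|_2\le C(nt)^{-1/2}$ for $t\ge\Delta t$, where $t'$ is the last grid time not exceeding $t$.

Let $\bar u$ be the piecewise constant extension of $u^n$, and let $\tilde u_t=P_tu_0+O_t+\int_0^tP_{t-s}b_n(\bar u_s)ds$. Use the above bounds with a union bound on the grid, and $\|\tilde u\|_*\le C(k^{3/2}+\|O\|_*)$ between grid points. We get $\sup|\tilde u-\bar u|\le Ck^{3/2}n^{-1/3}$, outside an event whose probability decays faster than any power of $n$. Thus $\tilde u$ solves \eqref{eq:spde} with drift $b_n$ plus a term bounded by $\Gamma=Ck^{7/2}n^{-1/3}\le Cn^{-1/24}$. It therefore lies between the solutions with data $(G_{1/k}h,g\pm\Gamma,u_0)$. By \eqref{eq:stab}, these are within $Cn^{-\kappa}$ of $u$ in $L^m$. On the exceptional event we use $|u^n|\le Ck^{3/2}+|O^n|$.
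\end{proof}

\section{Regularisation effect of the Gibbs measure}\label{sec:4}

In this section and the next, $b=\bb[h]$, and $u$ solves \eqref{eq:spde} with drift $b$ alone. Its Markov semigroup is denoted by $\mathcal P_t$.

\subsection{The Gibbs measure}

Let $h$ be smooth and $\Pi$-periodic, with $\Pi\ge1$ and $\|h\|_\infty\le M$. Consider the diffusion
\begin{equation}\label{eq:diff}
dv_x=h'(v_x)\,dx+dB_x,\qquad\text{with generator}\quad\mathcal L=\tfrac12\partial^2+h'\partial,
\end{equation}
and its transition density $q$. In the variable $\int e^{2h}$ the generator is $\frac12\partial(e^{4h}\partial)$. Aronson's bounds \cite{Ar} therefore hold with a constant depending on $M$ only:
\begin{equation}\label{eq:aronson}
C^{-1}x^{-1/2}e^{-C(z-z')^2/x}\le q_x(z,z')\le Cx^{-1/2}e^{-(z-z')^2/(Cx)} .
\end{equation}
Define a probability measure $\mu$ on $C(\T)/\Pi\mathbb Z$ by drawing $z\in[0,\Pi)$ with density proportional to $q_1(z,z)$, and then a bridge of \eqref{eq:diff} from $z$ to $z$. By Girsanov's theorem, $\mu$ is the Brownian loop measure weighted by $\exp\int_\T F(v_x)dx$, with $F$ as in \eqref{eq:bh}.

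Since $F'=b$, the classical theory of gradient equations applies (see e.g.\ \cite{Fu}). The measure $\mu$ is rotation invariant and is reversible for $u$. The Dirichlet form is $\int\|\nabla\Phi\|_2^2\,d\mu$, where $\nabla$ is the gradient in $L^2(\T)$, and the periodic $C^1_b$ functions on $L^2(\T)$ form a core. We write $\PP_\mu$ for the law of the stationary solution.

\begin{lemma}\label{lem:gibbs}
The following bounds hold with constants independent of $\Pi$.
\begin{enumerate}[label=(\alph*)]
\item Under $\mu$, $v_x$ has a density at least $c/\Pi$. The law of $v|_{[0,1/2]}$ is at most $C$ times that of \eqref{eq:diff} with a uniform starting point. For $L\ge\log^2\la$ we have $\mu(\G_L)\ge1-e^{-2L}$.
\item $\PP_\mu(\|u-u_0(0)\|_*>z)\le Ce^{-z^2/C}$.
\item If $\|w\|_\C\le M$ and $a\in(0,1)$, then $\mu(\|v-w\|_\infty\le a,\ \|v\|_\C\le C)\ge\Pi^{-1}\exp(-Ca^{-6})$.
\end{enumerate}
\end{lemma}

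\begin{proof}
(a) The first two claims follow from \eqref{eq:aronson}, as the density of $v|_{[0,1/2]}$ is proportional to $q_{1/2}(v_{1/2},v_0)$. Consequently $v_x-v_y$ is sub-Gaussian at scale $|x-y|^{1/2}$, and chaining gives the last claim.

(b) Subtract the weak formulations of the process and of its time reversal. The drifts cancel, so $\langle\varphi,u_t-u_s\rangle$ is half the difference of two centred Gaussian variables of variance $2|t-s|\|\varphi\|_2^2$ \cite{LZ}. Take for $\varphi$ a bump of mass one and width $|t-s|^{1/2}$ around $x$. Together with (a), this shows that $u_t(x)-u_s(y)$ is sub-Gaussian at scale $(|t-s|^{1/2}+|x-y|)^{1/2}$. Chaining concludes.

(c) Mollify $w$ into a function $\bar w$ with $\|\bar w-w\|_\infty\le a/2$ and Lipschitz constant $Ca^{-3}$. Take a mesh of $\T$ of size $\rho\asymp a^6$, so small that $\bar w$ varies by at most $\sqrt\rho$ on each cell. By \eqref{eq:aronson}, the probability that $|v-\bar w|\le\sqrt\rho$ at all mesh points is at least $\Pi^{-1}c^{1/\rho}$. Given such values, the pieces of $v$ are independent bridges. Each half of such a bridge has a bounded density with respect to the diffusion, run forwards or backwards. So each piece has $(\frac12-\varepsilon)$-H\"older seminorm at most $C\rho^\varepsilon$ with probability at least $1/2$. If this happens for all pieces, then $\|v-\bar w\|_\infty\le C\sqrt\rho\le a/2$ and $\|v\|_\C\le C$.
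\end{proof}

\subsection{Bounds on additive functionals}

From now on $h$ satisfies \eqref{eq:H}. Put
\begin{equation}\label{eq:par}
A_0=\la^{1-\theta},\qquad A=\la^\delta A_0,\qquad\ell=\sqrt\tau,\qquad\text{so that}\qquad A\ell^{1/2}=\la^{-\delta}.
\end{equation}
A function $f$ is \emph{admissible} if $f=-\mathcal L\psi$, where $\psi$ is smooth and $\|\psi^{(i)}\|_\infty\le2M\la^{i+1-\theta}$ for $0\le i\le4$. When $h$ is periodic, we take $\psi$ with the same period. Then
\[
\|f^{(i)}\|_\infty\le C\la^{3+i-\theta}\le\la^{3+i}\qquad(i\le2).
\]
The drift $b=-\mathcal Lh'$ is admissible. We write
\[
D^f_{s,t}=\int_s^tP_{t-s'}f(u_{s'})\,ds' .
\]
For a random field $Z$, the notation $\nabla^*Z$ means that $\int\Phi\,\nabla^*Z\,d\mu=\int\langle\nabla\Phi,Z\rangle d\mu$ for all $\Phi$ in the core.

\begin{lemma}\label{lem:stein}
Let $f$ be admissible and $\rho\le\ell$. Let $\varphi$ be supported in an interval of length $2\rho$, with $\|\varphi\|_\infty+\rho\|\varphi'\|_\infty\le1$. Then $\langle\varphi,f(v)\rangle=\nabla^*Z+Y$ holds $\mu$-almost surely, where for $2\le p\le\la^\delta$,
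\[
\big\|\|Z\|_2\big\|_{L^p(\mu)}\le Cp^2A_0\rho,\qquad\|Y\|_{L^p(\mu)}\le Cp^2A_0 .
\]
\end{lemma}

\begin{proof}
We may assume that $\varphi$ is supported in $[0,2\rho]$. By Lemma~\ref{lem:gibbs}(a), almost sure identities and moment bounds on $[0,3\rho]$ may be checked under \eqref{eq:diff}. It\^o's formula gives
\begin{equation}\label{eq:ito}
\int\varphi f(v)\,dx=\int\varphi'\psi(v)\,dx+\int\varphi\psi'(v)\,dB .
\end{equation}
Let $Z^0$ solve the ordinary differential equation
\[
(Z^0)'=h''(v)Z^0+\varphi\psi'(v),\qquad Z^0_0=0 .
\]
Let $Z=\chi Z^0$, where $\chi=1$ on $[0,2\rho]$, $\chi=0$ beyond $3\rho$, and $|\chi'|\le C/\rho$. The field $Z$ is adapted in $x$ and vanishes at both ends of $[0,3\rho]$, and $Z'$ is bounded for fixed $\la$. Integration by parts on Wiener space therefore gives $\nabla^*Z=\int Z'dv-\int Zb(v)dx$. Using \eqref{eq:ito} with $(Z,h')$ in place of $(\varphi,\psi)$, we find
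\[
\nabla^*Z=\int\big(Z'-h''(v)Z\big)dB=\int\varphi\psi'(v)\,dB+\int\chi'Z^0\,dB .
\]
So the decomposition holds with $Y=\int\varphi'\psi(v)dx-\int\chi'Z^0dB$. Since $\|\psi\|_\infty\le CA_0$, it remains to show that
\begin{equation}\label{eq:Z0}
\|Z^0_x\|_{L^p}\le CpA_0\rho^{1/2}\qquad(x\le3\rho).
\end{equation}

Let $\mathcal M_x=\exp\big(2\int_0^xh'(v)dB+2\int_0^xh'(v)^2dy\big)$. As $pA_0^2\rho\le1$, the variables $\mathcal M_x^{\pm1}$ are bounded in $L^{4p}$. It\^o's formula for $h(v)$ gives $\exp\int_0^xh''(v)dy=e^{2h(v_x)-2h(v_0)}\mathcal M_x^{-1}$. The function $\zeta(z)=2\int_{v_0}^ze^{-2h}\psi$ satisfies $\mathcal L\zeta=e^{-2h}\psi'$. Hence
\begin{align*}
e^{-2h(v_x)}\mathcal M_xZ^0_x&=\int_0^x\mathcal M\varphi\,\mathcal L\zeta(v)\,dy\\
&=\mathcal M_x\varphi(x)\zeta(v_x)-\int_0^x\zeta(v)\,d(\mathcal M\varphi)-\int_0^x\mathcal M\varphi\,\zeta'(v)\big(dB+2h'(v)dy\big),
\end{align*}
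where $d\mathcal M=\mathcal M(2h'(v)dB+4h'(v)^2dy)$. We have $|\zeta'|+|h'|\le CA_0$ and $\|\zeta(v_y)\|_{L^{4p}}\le CA_0\sqrt{p\rho}$. By the Burkholder--Davis--Gundy inequality, each term on the right is bounded in $L^{2p}$ by $CpA_0\rho^{1/2}$. This proves \eqref{eq:Z0}.
\end{proof}

\begin{proposition}\label{prop:ito}
Let $f$ be admissible, $t\le\tau$, $x\in\T$ and $\log^2\la\le L\le\la^{\delta/2}$. Then
\[
\PP_\mu\big(|D^f_{0,t}(x)|>L^CA_0t^{1/2}\big)\le e^{-L}.
\]
\end{proposition}

\begin{proof}
With a partition of unity, write $p_{\rho^2}(x,\cdot)$ as a combination of functions as in Lemma~\ref{lem:stein}, with coefficients of total mass $C/\rho$. Then $X_s(v):=P_{t-s}f(v)(x)$ equals $\nabla^*Z_s+Y_s$, with
\[
\big\|\|Z_s\|_2\big\|_{L^p}\le Cp^2A_0,\qquad\|Y_s\|_{L^p}\le Cp^2A_0(t-s)^{-1/2}.
\]
For $\nu>0$, the potential $\mathcal V_s=\nu X_s-\nu|Y_s|-\nu^2\|Z_s\|_2^2$ is integrable and bounded above. It satisfies
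\[
\int\mathcal V_s\Phi^2d\mu\le\int\big(2\nu\Phi\langle Z_s,\nabla\Phi\rangle-\nu^2\|Z_s\|_2^2\Phi^2\big)d\mu\le\int\|\nabla\Phi\|_2^2\,d\mu .
\]
A time-independent potential with this property generates a contractive Feynman--Kac semigroup on $L^2(\mu)$ \cite{Wu}. Averaging $\mathcal V_s$ over short time intervals and using Fatou's lemma, we obtain $\E_\mu\exp\int_0^t\mathcal V_s(u_s)ds\le1$. So with probability at least $1-e^{-2L}$,
\[
D^f_{0,t}(x)\le\int_0^t\big(|Y_s(u_s)|+\nu\|Z_s(u_s)\|_2^2\big)ds+2L/\nu .
\]
Take $\nu=(A_0t^{1/2})^{-1}$, and bound the integral by Markov's inequality with $p=4L$. The same argument applies to $-f$.
\end{proof}

\section{Regularisation properties of the linearised equation}\label{sec:5}

\subsection{The induction hypothesis}

Until Section~\ref{sec:54}, $h$ satisfies \eqref{eq:H} and has period $\Pi=\la^5$. Let $V=b'(u)$, and let $J_{s,t}$ be the propagator of $\partial_t=\Delta+V$. We identify operators with their kernels. For admissible $f$, define the operator $\Xi^f$ and the function $\eta^f$ by
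\[
\Xi^f_{s,t}=\int_s^tP_{t-s'}\,f'(u_{s'})\,J_{s,s'}\,ds',\qquad\eta^f_{s,t}=\int_s^tJ_{s',t}\big(f'(u_{s'})\big)\,ds' .
\]
Thus $\Xi^f_{s,t}$ is the derivative of $D^f_{s,t}$ with respect to $u_s$, and $\Xi^b_{s,t}=J_{s,t}-P_{t-s}$. The function $\eta^f$ is the response of $u$ to adding a multiple of $f'$ to the drift. We often omit the index $f$. For $s\le s'\le t$,
\begin{equation}\label{eq:comp}
\Xi_{s,t}=P_{t-s'}\Xi_{s,s'}+\Xi_{s',t}J_{s,s'},\qquad\eta_{s,t}=J_{s',t}\eta_{s,s'}+\eta_{s',t},\qquad D_{s,t}=P_{t-s'}D_{s,s'}+D_{s',t}.
\end{equation}
For $t-s\le\la^{-4}$, the bounds on $f$ and $V$ give, deterministically,
\begin{equation}\label{eq:micro}
|\Xi_{s,t}|\le C\la^{4-\theta}(t-s)\,p_{t-s},\qquad\|\eta_{s,t}\|_\infty+\la\|D_{s,t}\|_\infty\le C\la^{4-\theta}(t-s).
\end{equation}
In this section, \emph{grid times} are the multiples of $\la^{-4}$.

For a kernel $\mathsf K$, let $\|\mathsf K\|_R$ be the supremum of $e^{|x-y|/R}|\mathsf K(x,y)|$. Let $N_R(\mathsf K)$ be the supremum of the integrals of this function in either variable. Then $N_R$ is submultiplicative, and $\|\mathsf K\mathsf K'\|_R$ and $\|\mathsf K'\mathsf K\|_R$ are at most $N_R(\mathsf K)\|\mathsf K'\|_R$. Also $N_{R'}(\mathsf K)\le4R\|\mathsf K\|_R$ if $R'\ge2R$, and $N_R(P_t)\le C$ if $t\le R^2$.

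We say that a statement holds \emph{with high probability} (w.h.p.) if there is $C$ such that, for every $L\in[\log^2\la,\la^{1/C}]$ and every starting point $v\in\G_L$, it holds with probability at least $1-e^{-L}$. The sets $\G_L$ increase with $L$. So we may use such a statement with a power of $L$ in place of $L$, and take union bounds over $e^{CL}$ events. Constants and powers of $\log\la$ are absorbed into $L^C$.

For $\la^{-2}\le r_*\le\ell$, the hypothesis $\mathbf H(r_*)$ consists of two statements:
\begin{enumerate}[label=(\roman*)]
\item for each $r\le r_*$ and each admissible $f$, w.h.p.\ $\|\Xi^f_{0,r^2}\|_{L^Cr}\le L^CAr^{-1/2}$, with $C$ uniform in $r$ and $f$;
\item w.h.p.\ $u_t\in\G_{3L}$ for all $t\le r_*^2$.
\end{enumerate}

\begin{proposition}\label{prop:ind}
$\mathbf H(\ell)$ holds.
\end{proposition}

$\mathbf H(\la^{-2})$ follows from \eqref{eq:micro} and from the fact that w.h.p.\ $O_t\in\G_L$ for all $t\le1$. We shall show that $\mathbf H(r_*)$ implies $\mathbf H(\min(Kr_*,\ell))$, where
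\[
K=\la^{\delta/5}.
\]
At most $10/\delta$ steps are needed, so the exponent $C$ may grow at each step.

\subsection{Consequences of the hypothesis}

We assume $\mathbf H(r_*)$ throughout this subsection, and let $\la^{-3}\le r\le r_*$.

\begin{lemma}\label{lem:J}
There is an absolute constant $C_0$ such that w.h.p., for all $s\le t\le r^2$,
\[
N_{L^Cr}(J_{s,t})\le C_0\qquad\text{and}\qquad\|J_{s,t}-P_{t-s}\|_{L^\infty\to L^\infty}\le\la^{-\delta/2}.
\]
\end{lemma}

\begin{proof}
For grid times $s,t$, the Markov property, (i), (ii) and \eqref{eq:par} give $N_{L^Cr}(\Xi^b_{s,t})\le L^CAr^{1/2}\le L^C\la^{-\delta}$. We take a union bound over the grid, and reach the other times by composition using \eqref{eq:micro}.
\end{proof}

In particular, take $L$ to be a small power of $\la$. For $v\in\G_{\la^c}$, the operators $J_{s,t}$ are then bounded by $C_0$ on $L^\infty$ and on $L^2$, outside an event of probability $e^{-3\la^c}$.

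\begin{lemma}\label{lem:harnack}
Let $v,v'\in\G_{\la^c}$, and let $\Phi$ be bounded and measurable.
\begin{enumerate}[label=(\alph*)]
\item Let $\|k\|_\infty\le\la^{-7}$. There is a martingale with bracket at most $C\|k\|_2^2/r^2$, whose stochastic exponential $\mathcal Z$ at time $r^2$ satisfies
\[
\big|\mathcal P_{r^2}\Phi(v+k)-\E_v[\mathcal Z\,\Phi(u_{r^2})]\big|\le e^{-\la^c}\|\Phi\|_\infty .
\]
\item If $0\le\Phi\le1$, $\|v-v'\|_\infty\le\la$ and $\|v-v'\|_2\le Wr$, then
\[
\mathcal P_{r^2}\Phi(v)\le e^{C(1+W^2)}\max\big(\mathcal P_{r^2}\Phi(v'),e^{-\la^c/2}\big)^{1/3}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $w_t=(1-t/r^2)J_{0,t}k$. Then $u+w$ starts from $v+k$, equals $u$ at time $r^2$, and solves the equation with the additional adapted forcing
\[
\varphi_t=-r^{-2}J_{0,t}k+b(u_t)+b'(u_t)w_t-b(u_t+w_t).
\]
Switch the forcing off as soon as the $L^2$ or $L^\infty$ norm of $J_{0,t}k$ exceeds $C_0$ times that of $k$. This happens with probability at most $e^{-3\la^c}$. Before that time, $|\varphi_t|\le2r^{-2}|J_{0,t}k|$. Let $\mathcal Z$ be the Girsanov density that removes the stopped forcing. It is bounded in $L^2$, so the Cauchy--Schwarz inequality gives the claim.

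(b) Let $n=\lceil\la^8\rceil$, $k=(v-v')/n$ and $m_i=\max(\mathcal P_{r^2}\Phi(v'+ik),e^{-\la^c/2})$. In (a) we have $\|\mathcal Z\|_{L^{n+1}}\le e^{CW^2/n}$. H\"older's inequality gives $m_{i+1}\le e^{C(1+W^2)/n}m_i^{n/(n+1)}$. Iterate, and use $(n/(n+1))^n\ge1/3$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $I\subset\T$ be an interval. Let $v,\tilde v\in\G_L$ agree on $I$, with $\|v-\tilde v\|_\infty\le L$. Let $\tilde\xi$ equal $\xi$ on $I$, and equal either $\xi$ or an independent copy of it outside $I$. Use a tilde for the objects built from $(\tilde v,\tilde\xi)$. Then w.h.p., for all $s\le t\le r^2$ and all $x$ at distance at least $L^Cr$ from $\T\setminus I$,
\[
|D_{s,t}-\tilde D_{s,t}|(x)+|\eta_{s,t}-\tilde\eta_{s,t}|(x)+\int|\Xi_{s,t}-\tilde\Xi_{s,t}|(x,y)\,dy\le e^{-L}.
\]
\end{lemma}

\begin{proof}
Let $N=\lceil e^{2L}\rceil$ and $a\in\{0,1/N,\dots,1\}$. Let $u^a$ start from $(1-a)v+a\tilde v$. If the noises differ, let it be driven by $\xi$ on $I$ and by $\cos(\pi a/2)\xi+\sin(\pi a/2)\tilde\xi$ outside $I$. This is again a white noise. So w.h.p.\ the bounds of Lemma~\ref{lem:J} hold along every $u^a$, with a common range $R=L^Cr$.

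Let $\omega(x)=\exp(-\operatorname{dist}(x,\T\setminus I)/R)$. An operator with $N_R\le C$ maps functions bounded by $\omega$ to functions bounded by $C\omega$. By Gaussian estimates, w.h.p.\ the stochastic convolutions of the noises outside $I$ are bounded by $L\omega$ on $[0,r^2]$. Hence the solutions of the linear heat equation for $a$ and $a+1/N$ differ by a function $E$ with $|E|\le CL\omega/N$.

The linearisation of $u^{a+1/N}-u^a$ is $E_t+\int_0^tJ_{s,t}V_sE_s\,ds$, which is bounded by $\la^5\omega/N$. By Lemma~\ref{lem:lin}, the remainder is at most $\la^C/N^2$. Summing over $a$ gives
\[
|u-\tilde u|\le\la^C(\omega+1/N).
\]
The same bound then holds for the differences of $V$, $f(u)$ and $f'(u)$. Because $J_{s,t}-\tilde J_{s,t}=\int_s^t\tilde J_{s',t}(V-\tilde V)_{s'}J_{s,s'}ds'$, it also holds for $\int|J_{s,t}-\tilde J_{s,t}|(\cdot,y)dy$, and thus for the three quantities in the statement. Finally, $\omega(x)\le e^{-2L}$ at distance $2LR$ from $\T\setminus I$.
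\end{proof}

The next lemma transfers stationary estimates to every starting point in $\G_L$.

\begin{lemma}\label{lem:transfer}
For each $t\le r_*^2$ and each admissible $f$, w.h.p.
\[
\|D^f_{0,t}\|_\infty\le L^CA_0t^{1/2}\qquad\text{and}\qquad\|\eta^f_{0,t}\|_\infty\le L^CAt^{1/4}.
\]
\end{lemma}

\begin{proof}
Let $(X,y_t)$ stand for $(D,A_0t^{1/2})$ or $(\eta,At^{1/4})$. For $t\le\la^{-4}$ the bounds follow from \eqref{eq:micro}.

\emph{The stationary case.} We claim that
\begin{equation}\label{eq:stat}
\PP_\mu\big(|X_{0,t}(x)|>L^Cy_t\big)\le e^{-L}.
\end{equation}
For $D$ this is Proposition~\ref{prop:ito}. For $\eta$, note that reversing the path $u$ on $[0,t]$ turns $J_{0,s}(z,x)$ into $J_{t-s,t}(x,z)$. It therefore turns $\int\Xi_{0,t}(x',x)dx'$ into $\eta_{0,t}(x)$. Under $\PP_\mu$ these two variables have the same law, and \eqref{eq:stat} follows from (i) and Lemma~\ref{lem:gibbs}(a).

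\emph{The interval $[t/2,t]$.} Let $t=r^2\ge\la^{-4}$, $v\in\G_L$ and $x\in\T$. Let $L_1$ be a power of $L$, to be chosen. Put $\Phi(w)=\PP_w(|X_{0,t/2}(x)|>L_1^Cy_t)$, so that $\int\mathcal P_{t/2}\Phi\,d\mu\le e^{-L_1}$ by invariance. By Lemma~\ref{lem:gibbs}(a), the set of $v'\in\G_L$ with $|v'(x)-v(x)|\le\la^{-1}$ has $\mu$-measure at least $\la^{-7}$. It thus contains a point $v'$ with $\mathcal P_{t/2}\Phi(v')\le\la^7e^{-L_1}$.

Let $R=L^Cr$ be the distance required by Lemma~\ref{lem:local} for the parameter $7L$. Let $\chi$ take values in $[0,1]$, equal $1$ within distance $R$ of $x$, vanish beyond $2R$, and have Lipschitz constant $1/R$. Put $w=v'+\chi(v-v')$. On the support of $\chi$ we have $|v-v'|\le6LR^{1/2}$. Hence $w\in\G_{7L}$ and $\|w-v'\|_2\le L^Cr$, with $C$ independent of $L_1$. By Lemma~\ref{lem:harnack}(b), $\mathcal P_{t/2}\Phi(w)\le e^{-2L}$ if $L_1$ is a large enough power of $L$. Since $w=v$ within distance $R$ of $x$, Lemma~\ref{lem:local} shows that the solution started from $v$ satisfies $|X_{t/2,t}(x)|\le L^Cy_t$ w.h.p.

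\emph{Conclusion.} On the event of Lemma~\ref{lem:J}, $X_{t/2,t}$ has Lipschitz constant at most $\la^C$. A union bound makes the last estimate uniform in $x$. Finally, cut $[0,t]$ at the times $2^{-i}t$, down to $\la^{-4}$, and sum using \eqref{eq:comp}, \eqref{eq:micro} and Lemma~\ref{lem:J}.
\end{proof}

By (i), $\Xi_{0,r^2}$ has size $Ar^{1/2}$ as an operator. Its mean is smaller by a power of $K$. This is where the gap between $A_0$ and $A$ is used.

\begin{lemma}\label{lem:mean}
Let $\la^{-2}/2\le r\le r_*$ and $v\in\G_L$. Let $\|\varphi\|_1\le1$, $\|k\|_\infty\le1$ and $\|k\|_2^2\le CKr$. Let $\bar X$ be a random variable with $|\bar X|\le1$ that equals $\langle\varphi,\Xi^f_{0,r^2}k\rangle$ with probability at least $1-e^{-L}$. Then
\[
|\E\bar X|\le L^CK^{-3/2}Ar^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $r_1=r/K^3$ and $s=r_1^2$, and split $\Xi_{0,r^2}=P_{r^2-s}\Xi_{0,s}+\Xi_{s,r^2}J_{0,s}$. By (i), the first term contributes at most $L^CAr_1^{1/2}=L^CK^{-3/2}Ar^{1/2}$ w.h.p.

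For the second term, let $Q(w)=\langle\varphi,D^f_{s,r^2}\rangle$ for the solution started from $w$, and let $a=\la^{-20}$. By Lemmas~\ref{lem:J} and~\ref{lem:lin}, w.h.p.
\[
a^{-1}\big(Q(v+ak)-Q(v)\big)=\langle\varphi,\Xi_{s,r^2}J_{0,s}k\rangle+O(\la^{-7}).
\]
The left-hand side is always bounded by $2\la^{23}$, so the exceptional events are negligible in expectation.

We have $\E Q(w)=\mathcal P_s\Phi(w)$, where $\Phi(w)=\E_w\langle\varphi,D^f_{0,r^2-s}\rangle$. By Lemma~\ref{lem:transfer} and \eqref{eq:comp},
\[
\|\Phi(u_s)\|_{L^2(\PP_v)}\le\|Q(v)\|_{L^2}\le L^CA_0r .
\]
Apply Lemma~\ref{lem:harnack}(a) at scale $r_1$. There $\|\mathcal Z-1\|_{L^2}\le Ca\|k\|_2/r_1$, so
\[
a^{-1}|\E Q(v+ak)-\E Q(v)|\le L^C\,\frac{(Kr)^{1/2}}{r_1}\,A_0r=L^CK^{7/2}A_0r^{1/2}.
\]
Since $A_0=K^{-5}A$, the result follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ind}}

Assume $\mathbf H(r_*)$, and let $r_*<r'\le\min(Kr_*,\ell)$.

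\paragraph{Proof of (ii).} Apply Lemma~\ref{lem:transfer} with parameter $3L$, and recall \eqref{eq:par}. W.h.p., for all grid times $s<t\le1$ with $t-s\le r_*^2$ and $u_s\in\G_{3L}$,
\[
\|D^b_{s,t}\|_\infty\le L^C\la^{-2\delta}(t-s)^{1/4}\le K^{-2}(t-s)^{1/4}.
\]
Also w.h.p.\ $O_t\in\G_L$ for all $t\le1$. Suppose that $u_s\in\G_{3L}$ at all grid times up to a grid time $T\le(r')^2$. We sum at most $CK^2$ of these bounds and use \eqref{eq:micro} at the ends. This gives $\|D^b_{s,t}\|_\infty\le C(t-s)^{1/4}$ for all $s<t\le T+\la^{-4}$. By Lemma~\ref{lem:holder}, $u_t=P_tv+O_t+D^b_{0,t}$ belongs to $\G_{2L+C}\subset\G_{3L}$ up to time $T+\la^{-4}$. Induction on $T$ proves (ii) up to time $(r')^2$.

\paragraph{Proof of (i): reduction to a linear sum.} Let $n=\lceil(r'/r_*)^2\rceil$, so that $2\le n\le2K^2$. Put $r=r'/\sqrt n\in[r_*/2,r_*]$, $t_i=ir^2$ and $\Xi_i=\Xi^f_{t_i,t_{i+1}}$. Let $\sigma=Ar^{1/2}$. By \eqref{eq:par},
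\begin{equation}\label{eq:target}
\sigma\le K^{-5},\qquad A(r')^{-1/2}=n^{-1/4}\sigma/r\ge\tfrac12K^{-1/2}\sigma/r .
\end{equation}
By (ii), just proved, and $\mathbf H(r_*)$, there is $R'=L^Cr'$ such that w.h.p.\ $\|\Xi_i\|_{R'}\le L^C\sigma/r$ and $N_{R'}(\Xi_i)\le L^C\sigma$ for all $i<n$. The same holds with $b$ in place of $f$. By \eqref{eq:comp},
\begin{equation}\label{eq:sum}
\Xi_{0,t_m}=\sum_{i<m}P_{t_m-t_{i+1}}\,\Xi_i\,J_{0,t_i}\qquad(m\le n).
\end{equation}
For $f=b$, induction on $m$ gives $N_{R'}(J_{0,t_m}-P_{t_m})\le L^CK^2\sigma\le1$. For general $f$ we deduce the rough bound
\begin{equation}\label{eq:rough}
\|\Xi_{0,t_n}\|_{R'}\le L^CK^2\sigma/r\le\la\,A(r')^{-1/2}.
\end{equation}
It now suffices to show that w.h.p.
\begin{equation}\label{eq:goal}
\sup_{x,y}|\Xi_{0,t_n}(x,y)|\le L^CA(r')^{-1/2}.
\end{equation}
Indeed, the geometric mean of \eqref{eq:rough} and \eqref{eq:goal}, with weights $1/L$ and $1-1/L$, gives (i) with range $LR'$.

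In \eqref{eq:sum} with $m=n$, replacing each $J_{0,t_i}$ by $P_{t_i}$ changes the kernel by at most $L^CK^4\sigma^2/r$. This is acceptable by \eqref{eq:target}. After this replacement, each of the terms $i=0$ and $i=n-1$ contains a heat kernel at a time at least $t_n/2$. They are therefore bounded by $L^C\sigma/r'\le L^CA(r')^{-1/2}$. What remains is
\[
S(x,y)=\sum_{i=1}^{n-2}\langle\varphi_i,\Xi_ik_i\rangle,\qquad\varphi_i=p_{(n-1-i)r^2}(x,\cdot),\quad k_i=p_{ir^2}(\cdot,y).
\]
The function $S$ has Lipschitz constant at most $\la^C$. By a union bound, it is enough to estimate it at fixed $(x,y)$.

\paragraph{Proof of (i): fluctuation and mean.} Let $R=L^Cr$ be the distance required by Lemma~\ref{lem:local} for the parameter $3L$. Divide $\T$ into consecutive intervals $I_j$ with lengths in $[R,2R]$, their number being a multiple of three. Put
\[
X_{ij}=\langle\varphi_i\mathbf 1_{I_j},\Xi_ik_i\rangle,\qquad m_{ij}=L^C\sigma\|k_i\|_\infty\int_{I_j}\varphi_i ,
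\]
so that w.h.p.\ $|X_{ij}|\le m_{ij}$ for all $i,j$. Let $\bar X_{ij}$ be $X_{ij}$ truncated at $\pm m_{ij}$ if $u_{t_i}\in\G_{3L}$, and zero otherwise. Then w.h.p.\ $S=\sum_{i,j}\bar X_{ij}$. Write $\E_i$ for the conditional expectation given the noise up to time $t_i$.

Define $\tilde X_{ij}$ in the same way as $\bar X_{ij}$, from the same state $u_{t_i}$, but with the noise on $[t_i,t_{i+1}]$ replaced by a fresh independent copy outside $I_{j-1}\cup I_j\cup I_{j+1}$. By Lemma~\ref{lem:local}, w.h.p.\ $\sum_{i,j}|\bar X_{ij}-\tilde X_{ij}|\le\la^{-2}$. Given the past at time $t_i$, the variable $\tilde X_{ij}$ has the same law as $\bar X_{ij}$. Moreover, the variables $\tilde X_{ij}$ with $j$ in one class modulo three are conditionally independent.

Thus, within each class, the variables $\tilde X_{ij}-\E_i\bar X_{ij}$ are martingale differences in the lexicographic order, bounded by $2m_{ij}$. We have
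\[
\sum_{i,j}m_{ij}^2\le L^C\sigma^2R\sum_i\|k_i\|_\infty^2\|\varphi_i\|_2^2\le\frac{L^C\sigma^2}{r^2}\sum_{i=1}^{n-2}\frac1{i\sqrt{n-1-i}}\le\frac{L^C\sigma^2}{r^2\sqrt n}=\frac{L^CA^2}{r'} .
\]
By Azuma's inequality, w.h.p.
\[
\Big|S-\sum_{i,j}\E_i\bar X_{ij}\Big|\le L^CA(r')^{-1/2}.
\]

For the mean, the function $k=k_i/\|k_i\|_\infty$ satisfies $\|k\|_2^2\le\|k\|_1\le CKr$. Apply Lemma~\ref{lem:mean}, conditionally on the past, to $\bar X=\sum_j\bar X_{ij}/\|k_i\|_\infty$. We get
\[
\sum_i\Big|\E_i\sum_j\bar X_{ij}\Big|\le L^CK^{-3/2}\sigma\sum_{i<n}\frac1{r\sqrt i}\le L^CK^{-1/2}\sigma/r .
\]
By \eqref{eq:target}, this proves \eqref{eq:goal} and completes the induction. \qed

\subsection{Proof of Proposition \ref{prop:step}}\label{sec:54}

Apply Lemmas~\ref{lem:J} and~\ref{lem:transfer} with $r_*=\ell$. Use \eqref{eq:par}, a union bound over the grid times, and \eqref{eq:micro}. We obtain that w.h.p., for all $s\le t\le\tau$,
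\begin{equation}\label{eq:final}
\|J_{s,t}-P_{t-s}\|_{L^\infty\to L^\infty}\le\la^{-\delta/2},\qquad\|\eta^f_{0,t}\|_\infty\le\la^{-\delta/2},\qquad\|D^b_{0,\tau}\|_\infty\le\la^{-\delta}\tau^{1/4}.
\end{equation}
Periodicity is no longer needed. Indeed, the solution stays within $\la^4$ of $v(0)$ outside an event of probability $e^{-\la}$. So we may cut $h$ and $\psi$ off at distance $2\la^4$ from $v(0)$ and extend them with period $\la^5$, at the cost of increasing $M$. Furthermore, \eqref{eq:final} is an event about the path $u$. By Girsanov's theorem it still holds w.h.p.\ when a bounded term is added to the drift, with $J$, $\eta^f$ and $D^b$ defined by the same formulas along the new path. This already gives \eqref{eq:step1}.

Let $N=\lceil\la^{10}\rceil$. For $a\in\{0,1/N,\dots,1\}$, interpolate linearly between $(h^0,\varphi^0,v^0)$ and $(h^1,\varphi^1,v^1)$, and let $U^a$ be the corresponding solution. Differentiating \eqref{eq:bh}, we find
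\[
\partial_a\bb[h^a]=\la^{-1}f',\qquad f=-\big(\tfrac12\partial^2+(h^a)'\partial\big)\big(\la(h^1-h^0)\big),
\]
and $f$ is admissible for $h^a$. Take $L=\la^{2\cc}$ with $\cc$ small. With probability at least $1-\exp(-\la^\cc)$, \eqref{eq:final} then holds along every $U^a$.

The linearisation of $w=U^{a+1/N}-U^a$, with $g$ left out, is
\[
\bar w_t=\frac1N\Big(J_{0,t}k+\la^{-1}\eta^f_{0,t}+\int_0^tJ_{s,t}\varphi_s\,ds\Big).
\]
Let $\mathsf S=\la^{-1}+\|k\|_\infty+\tau\|\varphi\|_\infty$, so that $\la^{-1}\le\mathsf S\le4$. By \eqref{eq:final}, $\|\bar w\|_\infty\le e:=2\mathsf S/N$, and
\[
\Big\|N\bar w_\tau-P_\tau k-\int_0^\tau P_{\tau-s}\varphi_s\,ds\Big\|_\infty\le\la^{-\delta/2}\mathsf S .
\]
The remaining terms in the equation for $w$ are bounded by $M|w|+\la^5(w^2+N^{-2})$, and $N^{-1}\le\la e$. Lemma~\ref{lem:lin} gives $\|w-\bar w\|_\infty\le C(\tau+\la^{-3})\mathsf S/N$. Summing over $a$ yields \eqref{eq:step2}. \qed

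\appendix
\section{General lemmas}

\begin{lemma}\label{lem:holder}
Suppose that $D_{s,t}=P_{t-s'}D_{s,s'}+D_{s',t}$ and $\|D_{s,t}\|_\infty\le(t-s)^{1/4}$ for $0\le s\le s'\le t\le T\le1$. Then
\[
|D_{0,t}(x)-D_{0,s}(y)|\le C\big(|t-s|^{1/2}+|x-y|\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\rho=|x-y|$, and cut $[0,t]$ at the times $t-4^i\rho^2$, $i\ge0$. The piece ending at $t$ contributes at most $2\rho^{1/2}$ to $D_{0,t}(x)-D_{0,t}(y)$. The piece ending at $t-4^i\rho^2$ is smoothed by $P_{4^i\rho^2}$, so it contributes at most $C2^{-i}(2^i\rho)^{1/2}$. Summing gives the bound in space. For the bound in time, write $D_{0,t}-D_{0,s}=D_{s,t}+(P_{t-s}-1)D_{0,s}$.
\end{proof}

\begin{lemma}\label{lem:lin}
Let $T\le\tau$. Let $V$ be a bounded potential whose propagator satisfies $\|J_{s,t}\|_{L^\infty\to L^\infty}\le C_0$ on $[0,T]$. Let $E,\bar w,w$ be continuous, with
\[
\bar w_t=E_t+\int_0^tP_{t-s}(V_s\bar w_s)ds,\qquad w_t=E_t+\int_0^tP_{t-s}(V_sw_s+R_s)ds .
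\]
Assume that $\|\bar w\|_\infty\le e\le\la^{-8}$ and $|R|\le\Theta|w|+\la^7(w^2+e^2)$, where $0\le\Theta\le M$. Then
\[
\|w-\bar w\|_\infty\le C(\Theta\tau e+\la^7e^2).
\]
\end{lemma}

\begin{proof}
We have $w_t-\bar w_t=\int_0^tJ_{s,t}R_s\,ds$. This gives the stated bound as long as $\|w_t\|_\infty\le2e$. For large $\la$ the bound is smaller than $e$, so by continuity $\|w_t\|_\infty$ never reaches $2e$.
\end{proof}

\end{document}
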